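\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newtheorem*{SatelliteTheorem}{Theorem~\ref{thm:satellite}}
\newtheorem*{SumTheorem}{Theorem~\ref{thm:sum}}
\newtheorem*{ClosureTheorem}{Theorem~\ref{thm:closure}}
\newtheorem*{WindingTheorem}{Theorem~\ref{thm:winding}}
\newtheorem*{SurfaceTheorem}{Theorem~\ref{thm:surface}}
\newtheorem*{TunnelCorollary}{Corollary~\ref{coro:tunnel}}

\numberwithin{equation}{section}

\newcommand{\br}{\operatorname{br}}
\newcommand{\mr}{\operatorname{mr}}
\newcommand{\rr}{\operatorname{rr}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\waist}{\operatorname{waist}}
\newcommand{\Nbd}{\operatorname{Nbd}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hh}{\widehat{H}}
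\newcommand{\Yt}{\widetilde{Y}}

\begin{document}

\title{Satellites, surfaces, and meridional rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Meridional Rank Conjecture says that the bridge number of a knot is the
least number of meridians that generate its group. We prove group-theoretic
versions of the classical lower bounds for bridge number that come from
closed surfaces. Both of Schubert's inequalities, for satellites with
arbitrary pattern and for connected sums, hold for an invariant that bounds
the meridional rank from below. It follows that the conjecture is true for
every knot built from torus knots and knots of at most three bridges by
connected sums and by satellite operations for which Schubert's inequality
is an equality. These knots include all iterated cables and Whitehead
doubles of the initial knots, and all nonhyperbolic knots of tunnel number
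$1$. We also show that the meridional rank of every knot is at least its
representativity and greater than its waist.
\end{abstract}

\maketitle

\section*{Introduction}

The basic lower bounds for bridge number are due to
H. Schubert~\cite{Schubert, Schultens}. If $K$ is a satellite with
nontrivial companion $J$ and wrapping number $w$, then
$\br(K)\geq w\br(J)$, and for connected sums
$\br(K_1\# K_2)=\br(K_1)+\br(K_2)-1$. For tunnel number $1$ knots and
links, S. Cho and D. McCullough~\cite{CM} found a counterpart in which
bridge numbers add along a sequence of cabling constructions. Results of
this kind are proved by moving a surface or an arc into good position
relative to a bridge sphere.

It is a longstanding problem whether such bounds can be seen in the knot
group. The \textit{meridional rank} $\mr(K)$ is the least number of
meridians that generate the group of $K$. One always has
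$\mr(K)\leq\br(K)$, and the Meridional Rank Conjecture of S. Cappell and
J. Shaneson \cite[Problem 1.11]{Kirby} asserts equality. The geometric
proofs do not apply to $\mr(K)$, since a generating set does not come with
a sphere.

We will prove algebraic versions of both of Schubert's theorems. They are
stated for the \textit{reduced rank} $\rr(K)$, defined in
Section~\ref{sec:reduced}. It counts meridional generators, but makes no
charge for two kinds of dependent meridians. It satisfies
\[ 2\leq \rr(K)\leq \mr(K)\leq \br(K) \]
for every nontrivial knot.

\begin{SatelliteTheorem}[Satellite Theorem]
If $K$ is a satellite with nontrivial companion $J$ and wrapping number
$w\geq 1$, then $\rr(K)\geq w\rr(J)$. In particular, $\mr(K)\geq 2w$.
\end{SatelliteTheorem}

\begin{SumTheorem}[Connected Sum Theorem]
For nontrivial knots $K_1$ and $K_2$,
$\rr(K_1\# K_2)\geq \rr(K_1)+\rr(K_2)-1$.
\end{SumTheorem}

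Call a knot \textit{sharp} if $\rr(K)=\br(K)$, and call a satellite
\textit{tight} if $\br(K)=w\br(J)$. Cables, braided satellites, and
Whitehead doubles with any twisting are tight. So is every satellite knot
that has no essential tangle decomposition.

\begin{ClosureTheorem}[Closure Theorem]
Sharp knots satisfy the Meridional Rank Conjecture. Connected sums of sharp
knots are sharp, and so are tight satellites of nontrivial sharp knots. The
following knots are sharp: torus knots, knots of bridge number at most $3$,
and knots $K$ with $\br(K)\leq 2g(K)$ that have a Coxeter quotient of rank
$\br(K)$.
\end{ClosureTheorem}

\noindent Here $g(K)$ is the genus, and a Coxeter quotient is required to
send meridians to reflections. One application is the following.

\begin{TunnelCorollary}
The Meridional Rank Conjecture holds for every nonhyperbolic tunnel number
$1$ knot, and for every tunnel number $1$ link with no hyperbolic component.
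\end{TunnelCorollary}

Earlier work treats particular patterns. C. Cornwell and
D. Hemminger~\cite{CH} proved the conjecture for certain braided
satellites. The closest result to ours is that of M. Boileau, E. Dutra,
Y. Jang, and R. Weidmann~\cite{BDJW}, who proved it for all knots built
from ``meridionally tame'' knots by connected sums and braid patterns. For
a general prime satellite, Boileau, Jang, and Weidmann~\cite{BJW} obtained
$\mr(K)\geq 4$. Whitehead doubles were studied in \cite{BK, Dutra}, and
recently H. Gao, S. Gu, Z. Li, and J. Wang~\cite{GGLW} proved the
conjecture for the iterated untwisted Whitehead doubles of $2$-bridge
knots. Meridionally tame knots are sharp, so the Closure Theorem contains
the main theorem of~\cite{BDJW}, as well as this result of~\cite{GGLW}. It
also shows that the $N$-fold Whitehead double of the square knot has
meridional rank $3\cdot 2^N$, which is left open for $N\geq 2$
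in~\cite{GGLW}.

The same method gives two theorems whose statements do not involve the
reduced rank. The first compares the meridional ranks of a satellite and an
arbitrary companion.

\begin{WindingTheorem}[Winding Number Theorem]
If $K$ is a satellite with nontrivial companion $J$ and winding number
$n\geq 1$, then $\mr(K)\geq n\min\{\mr(J),2g(J)\}$.
\end{WindingTheorem}

\noindent The second applies to hyperbolic knots as well.
M. Ozawa~\cite{OzawaRep, OzawaWaist} bounded the bridge number from below
using the \textit{representativity} and the \textit{waist}, whose
definitions are recalled in Section~\ref{sec:surfaces}.

\begin{SurfaceTheorem}[Surface Theorem]
For every nontrivial knot, $\mr(K)\geq \rep(K)$ and
$\mr(K)\geq\waist(K)+1$.
\end{SurfaceTheorem}

\noindent The first inequality strengthens Ozawa's bound
$\br(K)\geq\rep(K)$. For torus knots it is the theorem of M. Rost and
H. Zieschang~\cite{RZ}.

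We do not know whether $\rr(K)=\mr(K)$ for all knots, so we do not obtain
the inequality $\mr(K)\geq w\mr(J)$ for every companion. Nor do we settle
the conjecture for hyperbolic tunnel number $1$ knots.

The paper is arranged as follows. Section~\ref{sec:reduced} defines the
reduced rank. Section~\ref{sec:planar} contains the main geometric step,
the Wrapping Lemma: fewer than $w$ meridians of a pattern cannot generate
any nontrivial element of the companion torus. Section~\ref{sec:trees}
reviews folding of trees, and Section~\ref{sec:surfaces} combines the two
to prove the Surface Theorem. The Satellite, Connected Sum, and Winding
Number Theorems are proved in Sections~\ref{sec:satellite}, \ref{sec:sum},
and~\ref{sec:winding}. Sharp knots are the subject of
Section~\ref{sec:sharp}, and Section~\ref{sec:tunnel} treats tunnel
number~$1$.

\section{The reduced rank}
\label{sec:reduced}

Let $W$ be either $S^3$ or a compact $3$-dimensional submanifold of $S^3$
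whose boundary is a connected surface of positive genus. Let $K$ be an
oriented knot in the interior of $W$, and put $Y=\overline{W-\Nbd(K)}$.
Write $P$ for the image of $\pi_1(\partial\Nbd(K))$ in $\pi_1(Y)$, and
$x\in P$ for the meridian. For $g\in\pi_1(Y)$, we call $gxg^{-1}$ a
\textit{meridian} and $(gPg^{-1},gxg^{-1})$ a \textit{peripheral pair.}

The \textit{$k$-subgroups} of $\pi_1(Y)$ are those produced by finitely
many applications of the following rules.
\begin{enumerate}
\item[(R0)] The trivial subgroup is a $0$-subgroup, and the subgroup
generated by a meridian is a $1$-subgroup.
\item[(R1)] If $H$ is a $k$-subgroup and $H'$ is a $k'$-subgroup, then
$\langle H,H'\rangle$ is a $(k+k')$-subgroup.
\item[(R2)] If in addition $H\cap H'$ contains a meridian, then
$\langle H,H'\rangle$ is a $(k+k'-1)$-subgroup.
\item[(R3)] If $H$ is a $k$-subgroup and $(P',x')$ is a peripheral pair
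with $H\cap P'\neq 1$, then $\langle H,x'\rangle$ is a $k$-subgroup.
\end{enumerate}
A subgroup may be a $k$-subgroup for several values of $k$. A subgroup
generated by $k$ meridians is a $k$-subgroup, and every $k$-subgroup is
generated by finitely many meridians. Conjugates of $k$-subgroups are
$k$-subgroups. The only $0$-subgroup is the trivial one, so the
construction of a $k$-subgroup involves only $k'$-subgroups with
$k'\leq k$.

When $W=S^3$, the \textit{reduced rank} $\rr(K)$ is the least $k$ for which
the whole knot group is a $k$-subgroup. Clearly $\rr(K)\leq\mr(K)$.

The rules are chosen so that they control the first $L^2$-Betti number.

\begin{lemma}
If $Y$ is irreducible and $H$ is a nontrivial $k$-subgroup of $\pi_1(Y)$,
then $b_1^{(2)}(H)\leq k-1$.
\label{lem:betti}
\end{lemma}

\begin{proof}
We use the cocycle argument of J. Peterson and A. Thom~\cite{PT}. The group
$\pi_1(Y)$ is torsion-free. Let $\U$ be its algebra of affiliated
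operators, and for a nontrivial subgroup $H$ put
$z(H)=\dim_{\U}Z^1(H;\U)$. Then $z(H)=b_1^{(2)}(H)+1$ by~\cite{PT}. In
particular, $z(H)=1$ when $H$ is abelian.

Restriction imbeds $Z^1(\langle H,H'\rangle;\U)$ in
$Z^1(H;\U)\oplus Z^1(H';\U)$, so $z(\langle H,H'\rangle)\leq z(H)+z(H')$.
If $1\neq h\in H\cap H'$, the image lies in the kernel of the map
$(c,c')\mapsto c(h)-c'(h)$. This map is onto $\U$, as one sees using inner
cocycles, because $h-1$ is invertible in $\U$. In this case, therefore,
$z(\langle H,H'\rangle)\leq z(H)+z(H')-1$.

Thus (R1) and (R2) preserve the inequality $z\leq k$. For (R3), choose
$1\neq h\in H\cap P'$ and take $H'$ to be the abelian group
$\langle h,x'\rangle$.
\end{proof}

\section{Planar surfaces and the Wrapping Lemma}
\label{sec:planar}

For braid patterns, the key point in \cite[Lemma 2]{BDJW} is that a
covering space of a punctured disk is planar when its group is generated by
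boundary curves. We will use a $3$-dimensional analogue.

Assume that $Y$ is irreducible. Let $H$ be a nontrivial finitely generated
subgroup of $\pi_1(Y)$, let $\Yt$ be the corresponding covering space, and
fix finitely many disjoint simple closed curves in $\partial\Yt$. By the
relative core theorem~\cite{McCullough}, there is a compact submanifold
$N\subset\Yt$ which meets $\partial\Yt$ in annular neighborhoods of these
curves, and for which $\pi_1(N)\to\pi_1(\Yt)$ is an isomorphism. After
adding balls, we may assume that $N$ is irreducible. By a theorem of
J. Lott and W. L\"uck~\cite{LL}, $b_1^{(2)}(H)=-\chi(N)$.

Suppose that some of the curves, $\alpha_1,\ldots,\alpha_s$, normally
generate $H$. Attaching $2$-handles to $N$ along them gives a simply
connected manifold $\widehat N$, whose boundary must consist of spheres.
Removing thin open annuli about the $\alpha_i$ from $\partial N$ therefore
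leaves a collection of planar surfaces. We call them the \textit{pieces}
of~$\partial N$.

\begin{lemma}
Let $Y$ be irreducible, and let $\Yt$ be the covering space for a
$k$-subgroup $H$. Let $\gamma$ be a simple closed curve in $\partial\Yt$
that is not contractible in $\Yt$, and assume that its component of
$\partial\Yt$ contains no closed lift of the meridian. Then there is a
connected planar surface $Q\subset\Yt$ whose boundary consists of $\gamma$
and at most $k$ closed lifts of meridian curves. A collar of $\partial Q$
in $Q$ lies in $\partial\Yt$.
\label{lem:planar}
\end{lemma}

\begin{proof}
Since $H$ is generated by finitely many meridians, it is normally generated
by closed lifts $\alpha_1,\ldots,\alpha_s$ of a meridian curve. These are
disjoint from $\gamma$. Construct $N$ using $\gamma$ and the $\alpha_i$. No
piece is a sphere, since $N$ is irreducible, and no piece is a disk, since
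meridians are nontrivial. By Lemma~\ref{lem:betti}, the sum of $-\chi$ over
the pieces is
\[ -\chi(\partial N)=-2\chi(N)\leq 2k-2\ .\]
So the piece containing $\gamma$ has at most $2k$ boundary circles. It is
separated by $\gamma$, and we take $Q$ to be a side that contains at most
$k$ of them.
\end{proof}

We need a form of the Loop Theorem that keeps count of intersections with
$K$. It comes from the usual proof, together with a homological observation
in the spirit of A. Shapiro and J. H. C. Whitehead~\cite{SW}.

\begin{lemma}
Let $f\colon (D^2,\partial D^2)\to (W,\partial W)$ be transverse to $K$,
with $|f^{-1}(K)|\leq k$ and with $f|_{\partial D^2}$ essential in
$\partial W$. Then $\partial W$ has an imbedded compressing disk in $W$
that meets $K$ in at most $k$ points.
\label{lem:loop}
\end{lemma}

\begin{proof}
Put $f$ in general position, so that $K$ misses its singular set. Build the
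tower of double coverings of regular neighborhoods, as in \cite{Stallings}
or \cite[Section 3.1]{Hatcher}. At the top is a regular neighborhood $M$ of
the image of a lift $f'$ of $f$, with $H_1(M;\Z/2)=0$. The preimage of $K$
in $M$ consists of at most $k$ short arcs, each crossing $f'(D^2)$ once.

The preimage of $\partial W$ is a planar surface $R$ in one of the boundary
spheres of $M$. Some circle of $\partial R$ projects to an essential loop
of $\partial W$, and it bounds a disk $D'$ in $\overline{\partial M-R}$. If
both ends of one of the short arcs were in $D'$, then that arc and a path
in $D'$ would form a loop crossing $f'(D^2)$ exactly once. This is
impossible since $H_1(M;\Z/2)=0$. So $D'$, pushed slightly into $M$, meets
the preimage of $K$ at most $k$ times.

The descent of the tower consists of cutting and pasting along double
curves, which may be taken to miss the preimage of $K$. Each such operation
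uses every part of the disk at most once. Hence the number of intersections
does not increase.
\end{proof}

When $W\neq S^3$, let $w(W,K)$ be the least number of points in which $K$
meets a compressing disk for $\partial W$ in $W$, and put $w(W,K)=\infty$
if there is no such disk. For a solid torus this is the \textit{wrapping
number.} If $w(W,K)\geq 1$, then $\pi_1(\partial W)$ injects
into~$\pi_1(Y)$.

\begin{lemma}[Wrapping Lemma]
If $k<w(W,K)$, then every $k$-subgroup of $\pi_1(Y)$ meets every conjugate
of $\pi_1(\partial W)$ trivially.
\label{lem:wrapping}
\end{lemma}

\begin{proof}
If $w(W,K)=\infty$, then $\pi_1(\partial W)$ injects into $\pi_1(W)$, while
meridians die there. Otherwise $1\leq w(W,K)<\infty$. Then $K$ lies in no
ball in $W$, so $Y$ is irreducible.

Suppose that a $k$-subgroup meets a conjugate of $\pi_1(\partial W)$
nontrivially. Some component of the preimage of $\partial W$ in its
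covering space then contains an essential simple closed curve $\gamma$.
Project the surface $Q$ of Lemma~\ref{lem:planar} to $Y$, and cap off its
other boundary circles with meridian disks of $\Nbd(K)$. The result is a
singular disk as in Lemma~\ref{lem:loop}, so $w(W,K)\leq k$.
\end{proof}

The same surfaces limit the ways in which rule (R3) can enlarge a subgroup.

\begin{lemma}
Let $H$ be a $k$-subgroup of the group of a nontrivial knot $J$, with
$k<2g(J)$. Let $(P',x')$ be a peripheral pair with $H\cap P'\neq 1$ and
$x'\notin H$. Then $H\cap P'=\langle (x')^j\rangle$, where $j$ is odd and
$3\leq j\leq k$.
\label{lem:genus}
\end{lemma}

\begin{proof}
The component of $\partial\Yt$ with group $H\cap P'$ contains no closed
lift of the meridian, so Lemma~\ref{lem:planar} applies to its essential
simple closed curves.

If $H\cap P'$ is not contained in $\langle x'\rangle$, choose $\gamma$ to
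run $a\neq 0$ times in the longitudinal direction. Then $Q$ maps to a
singular surface representing $a$ times a generator of $H_2(Y,\partial Y)$.
D. Gabai proved that singular surfaces define the same Thurston norm as
imbedded ones \cite[Corollary 6.18]{Gabai}. Hence
$k-1\geq-\chi(Q)\geq |a|(2g(J)-1)$, contrary to hypothesis.

So $H\cap P'=\langle (x')^j\rangle$ with $j\geq 2$, and we take $\gamma$ to
be a $j$-fold cover of a meridian curve. Since $\partial Q$ is
null-homologous in $Y$, we have $j\leq k$.

For the parity, trivialize the tangent bundle of $S^3$. The surface $Q$ is
immersed in $S^3$. Along each boundary circle, the tangent vector and the
normal to $Q$ determine a loop of frames, and so a class in
$\pi_1(\mathrm{SO}(3))=\Z/2$. Compare these frames with those obtained by
regarding $Q$ as a domain in the plane. The latter extend over $Q$, and
each boundary circle has rotation number $\pm1$ with respect to them. So
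the sum of the classes is $|\partial Q|$ modulo $2$. A meridian has class
$1$ and $\gamma$ has class $j$, and therefore $j$ is odd.
\end{proof}

In particular, (R3) never enlarges a $1$-subgroup of the group of $J$. All
$1$-subgroups are then cyclic, so $\rr(J)\geq 2$ for every nontrivial
knot~$J$.

\section{Labeled trees}
\label{sec:trees}

This section sets up a simple version of folding for graphs of groups
\cite{BF, KWM}. Folding was applied to meridional rank in \cite{BJW, BDJW}.

Let $G$ be an amalgamated free product, acting on its Bass-Serre tree
$X$~\cite{Serre}. A \textit{labeled tree} is a tree $T$ with a simplicial
map $t\mapsto\bar t$ to $X$ that sends edges to edges, together with a
subgroup $H_t\leq G_t$ for each vertex $t$. Here $G_t$ denotes the
stabilizer of $\bar t$, and similarly $G_e$ for an edge $e$. The group
generated by all the labels $H_t$ is denoted by $H(T)$. To
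\textit{translate} part of $T$ by $g\in G$ is to compose its map to $X$
with $g$ and to conjugate its labels by~$g$.

A labeled tree is \textit{folded} if
\begin{enumerate}
\item[(F1)] $H_t\cap G_e=H_{t'}\cap G_e$ for each edge $e=[t,t']$, and
\item[(F2)] distinct edges at a vertex $t$ have images in distinct
$H_t$-orbits.
\end{enumerate}

\begin{lemma}
Let $T$ be folded, and put $H=H(T)$. Then $H\bar T$ is a subtree of $X$
whose quotient by $H$ is $T$, and $H\cap G_t=H_t$ for every vertex~$t$.
\label{lem:folded}
\end{lemma}

\begin{proof}
By (F1), $T$ is a tree of groups with edge groups $H_t\cap G_e$. Its
fundamental group $\Pi$ maps onto $H$, and its Bass-Serre tree maps
equivariantly to $X$. The edges of that tree at $t$ correspond to the
cosets in the sets $H_t/(H_t\cap G_e)$, and by (F2) they have distinct
images. A locally injective map of trees is injective. So the kernel of
$\Pi\to H$ fixes $t$, and hence is trivial. The lemma follows.
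\end{proof}

Suppose that (F2) fails, so that there are edges $e=[t,a]$ and $e'=[t,a']$
and an element $h\in H_t$ with $h\bar e'=\bar e$. Translate the branch of
$T$ that begins with $e'$ by $h$. Then identify $e'$ with $e$, and give the
vertex $a=a'$ the label $\langle H_a,hH_{a'}h^{-1}\rangle$. This operation
is a \textit{fold at $t$.} It does not change $H(T)$, and it reduces the
number of vertices of a finite tree.

\section{Representativity and waist}
\label{sec:surfaces}

For a closed connected surface $F\subset S^3$ of positive genus that
contains $K$, let $\rep(F,K)$ be the least value of $|\partial D\cap K|$
over the compressing disks $D$ for $F$ in $S^3$. The
\textit{representativity} $\rep(K)$ is the maximum of $\rep(F,K)$ over all
such $F$~\cite{OzawaRep}. For a closed connected incompressible surface $F$
in $S^3-K$, consider instead the least value of $|D\cap K|$. The maximum of
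these numbers is $\waist(K)$~\cite{OzawaWaist}.

\begin{theorem}[Surface Theorem]
For every nontrivial knot, $\mr(K)\geq \rep(K)$ and
$\mr(K)\geq\waist(K)+1$.
\label{thm:surface}
\end{theorem}

\begin{proof}
Let the group of $K$ be generated by the meridians $g_ixg_i^{-1}$, for
$1\leq i\leq k$.

Suppose first that $K\subset F$ and $k<\rep(F,K)$. Let $W^+$ and $W^-$ be
the two sides of $F$, and let $K^\pm$ be a parallel copy of $K$ pushed
slightly into $W^\pm$. We claim that $w(W^\pm,K^\pm)\geq\rep(F,K)$.

Let $Z$ be the annulus between $K$ and $K^+$. Among the compressing disks
in $W^+$ that meet $K^+$ minimally, choose $D$ so that $D\cap Z$ has the
fewest components. No circle of $D\cap Z$ is contractible in $Z$, since we
could surger $D$ along an innermost one. No arc has both ends on $K$, since
surgery along an outermost one would give two disks, at least one of them a
compressing disk with fewer intersections with $Z$. So each point of
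$\partial D\cap K$ is joined by an arc to a point of $D\cap K^+$. This
proves the claim for $W^+$, and $W^-$ is similar.

The group $G$ of the link $K^+\cup K^-$ is generated by the image of the
group of $K$ together with meridians $x^+$ and $x^-$ of the two components,
where $x=x^+x^-$. The $2k$ elements $g_ix^\pm g_i^{-1}$ generate a subgroup
that contains the image of the group of $K$. This subgroup therefore
contains the $g_i$, and so also $x^\pm$. Thus $G$ is generated by $k$
meridians of each component.

By the claim, $F$ is incompressible in the complement of the link, so it
splits $G$ as an amalgam. Each of our generators is a meridian in the
stabilizer of some vertex of $X$. Take a finite subtree containing these
vertices, label each vertex by the generators assigned to it, and fold
until (F2) holds. Each label is now generated by at most $k$ meridians of
its vertex group. By the Wrapping Lemma it meets the adjacent edge groups
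of $X$ trivially, so (F1) holds as well. But then Lemma~\ref{lem:folded}
gives $H_t=G\cap G_t=G_t$, which contains those edge groups. This is a
contradiction.

Now let $F$ be incompressible in $S^3-K$, with sides $W\supset K$ and $W'$,
and suppose that $k\leq w(W,K)$. Split the group $G$ of $K$ along $F$, and
fold as before. If every label is generated by fewer than $k$ meridians, we
reach the same contradiction. Otherwise all the generators lie in one
label, so $G$ is the vertex group on the side containing $K$. Then
$\pi_1(F)\to\pi_1(W')$ is an isomorphism, which is impossible since
$H_1(W')$ has half the rank of~$H_1(F)$.
\end{proof}

Neither inequality can be improved by an additive constant. Torus knots
have $\rep(K)=\br(K)$, and there are $3$-bridge knots of waist
$2$~\cite{OzawaWaist}.

\section{Absorption and the Satellite Theorem}
\label{sec:satellite}

Let $J$ be a nontrivial knot, and let $K$ be a knot in $V=\Nbd(J)$ with
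wrapping number $w\geq 1$. The group of $K$ is $G=A*_CB$, where $A$ is the
group of $J$, $B=\pi_1(V-K)$, and $C=\pi_1(\partial V)$. Let $\mu\in C$ be
the meridian of $J$, and let $B_0$ be the kernel of $B\to\pi_1(V)=\Z$.

We call the vertices $gA$ of $X$ \textit{outer} and the vertices $gB$
\textit{inner,} and use the same words for vertices of labeled trees. For
an edge $e=gC$ put $\mu_e=g\mu g^{-1}$, so that $(G_e,\mu_e)$ is a
peripheral pair in the group of its outer vertex. For an inner vertex
$u=gB$ put $N_u=gB_0g^{-1}$. This normal subgroup of $G_u$ contains all the
meridians of $K$ in $G_u$. Since $C$ maps onto $\pi_1(V)$ with kernel
$\langle\mu\rangle$, we have the following two facts:
\begin{enumerate}
\item[(i)] $N_u\cap G_e=\langle\mu_e\rangle$ for every edge $e$ at $u$.
\item[(ii)] $N_u$ acts transitively on the edges at $u$.
\end{enumerate}

Let $T$ be a labeled tree. An inner vertex $u$ of $X$ is \textit{filled} by
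$T$ if there are an outer vertex $v$ of $T$ and an edge $e=[\bar v,u]$ of
$X$ with $\mu_e\in H_v$. Let $\Hh(T)$ be the group generated by $H(T)$ and
the groups $N_u$ of all the filled vertices. The point of this enlargement
is that it does not affect the existing labels.

\begin{lemma}
Suppose that $T$ is folded, and that $\mu_e\notin H_v$ whenever $e$ is an
edge of $T$ with outer vertex $v$. Then $\Hh(T)\cap G_t=H_t$ for every
vertex $t$ of~$T$.
\label{lem:filled}
\end{lemma}

\begin{proof}
For each outer vertex $v$, choose one edge from each $H_v$-orbit of edges
$e=[\bar v,u]$ of $X$ with $\mu_e\in H_v$. Attach a copy of it to $T$ at
$v$, and label the new vertex by $N_u(H_v\cap G_e)$. By (i), this label
meets $G_e$ in $H_v\cap G_e$. By hypothesis, the new edges are not in the
$H_v$-orbits of old ones. So the enlarged tree is folded. Its labels
generate $\Hh(T)$, and Lemma~\ref{lem:folded} applies.
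\end{proof}

We now introduce a second operation on finite labeled trees. Let $u$ be an
inner vertex of $T$ with $H_u\leq N_u$, and let $e_i=[u,v_i]$, for
$1\leq i\leq m$, be the edges at $u$. (If there are none, first attach one,
giving its other vertex the trivial label.) By (ii), there are $b_i\in N_u$
with $b_i\bar e_i=\bar e_1$ and $b_1=1$. Delete $u$ and its edges, and
translate the branch containing $v_i$ by $b_i$. Then identify all the $v_i$
to a single vertex with label
\begin{equation}
\langle\, \mu_{e_1},\; b_1H_{v_1}b_1^{-1},\ldots,\;
b_mH_{v_m}b_m^{-1}\,\rangle\ .
\label{eq:absorb}
\end{equation}
We say that $u$ has been \textit{absorbed along $e_1$.} The new tree fills
$\bar u$, so its group $\Hh$ contains $H_u$ and the $b_i$. It therefore
contains $\Hh(T)$. A fold, too, can only enlarge~$\Hh(T)$.

\begin{theorem}[Satellite Theorem]
If $K$ is a satellite with nontrivial companion $J$ and wrapping number
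$w\geq 1$, then $\rr(K)\geq w\rr(J)$. In particular, $\mr(K)\geq 2w$.
\label{thm:satellite}
\end{theorem}

\begin{proof}
A \textit{weighted tree} is a finite labeled tree with a weight $k_t$ at
each vertex, such that $H_t$ is a $k_t$-subgroup of $G_t$. At outer
vertices this refers to the meridians of $J$, and at inner vertices to
those of $K$. Its \textit{cost} is
\[ w\sum_{v\text{ outer}}k_v+\sum_{u\text{ inner}}k_u\ .\]
None of the following moves increases the cost.
\begin{enumerate}
\item[(a)] Fold, adding the weights of the identified vertices.
\item[(b)] If an edge $e=[u,v]$, with $v$ outer, has $H_v\cap G_e\neq 1$,
absorb $u$ along $e$. By (R3) and (R1), the label~\eqref{eq:absorb} may be
given weight $\sum k_{v_i}$. The cost drops by $k_u$.
\item[(c)] If $k_u\geq w$ for an inner vertex $u$, absorb $u$, and give
the label~\eqref{eq:absorb} weight $1+\sum k_{v_i}$.
\end{enumerate}
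Absorption reduces the number of inner vertices. Folding reduces the total
number of vertices and creates no inner ones. So after finitely many moves
we reach a tree that admits none, which we call \textit{reduced.} In a
reduced tree, every label meets the groups of its edges trivially. At outer
vertices this holds because (b) does not apply, and at inner vertices it
follows from the Wrapping Lemma. Lemma~\ref{lem:filled} then gives
\begin{equation}
\Hh(T)\cap G_t=H_t\quad\text{for every vertex $t$ of a reduced tree $T$.}
\label{eq:reduced}
\end{equation}

Given a weighted tree and an inner vertex $u_0$ of $X$, we can attach a
trivially labeled path that reaches $u_0$, and then reduce. At every stage,
some $\Hh$-translate of $u_0$ is either the image of a vertex or is filled.
Translating the final tree by an element of its group $\Hh$, we may assume
that this is true of $u_0$ itself. We call this process \textit{positioning
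at $u_0$.} It does not increase the cost or decrease~$\Hh$.

We claim that every $k$-subgroup of $G$ is contained in $\Hh(T)$ for some
weighted tree $T$ of cost at most $k$. The proof is by induction on the
construction of the subgroup. For (R0), use a single inner vertex. For
(R1), connect the two trees by a path whose interior vertices have trivial
labels.

For (R3), let $H\leq\Hh(T)$. The pair $(P',x')$ is a peripheral pair in
$G_{u_0}$ for some inner vertex $u_0$, and we position $T$ at $u_0$. If
$u_0$ is filled, then $x'\in N_{u_0}\leq\Hh(T)$ already. If $u_0=\bar u$,
then $H_u\cap P'\neq 1$ by~\eqref{eq:reduced}. So we may add $x'$ to $H_u$
without changing its weight.

For (R2), let $H\leq\Hh(T)$ and $H'\leq\Hh(T')$, and let $x'\in H\cap H'$
be a meridian in $G_{u_0}$. Position both trees at $u_0$. We must combine
them at a saving of at least $1$. Up to symmetry, there are three cases.
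\begin{enumerate}
\item[(1)] $u_0$ is the image of vertices $u\in T$ and $u'\in T'$. Both
labels contain $x'$, by~\eqref{eq:reduced}. Identify $u$ with $u'$. By (R2)
in $G_{u_0}$, the label $\langle H_u,H_{u'}\rangle$ may be given weight
$k_u+k_{u'}-1$.
\item[(2)] $u_0$ is the image of $u\in T$, and is filled by $T'$ from a
vertex $v'$. Connect $u$ to $v'$ by an edge, and apply move (b) to it. This
saves $k_u$, which is positive since $x'\in H_u$.
\item[(3)] $u_0$ is filled by both trees, from vertices $v$ and $v'$ along
edges $e$ and $e'$ of $X$. Translating $T'$ by an element of
$N_{u_0}\leq\Hh(T')$, we may assume that $e'=e$. Identify $v$ with $v'$.
Both labels contain $\mu_e$, so (R2) in $G_v$ saves $w$.
\end{enumerate}
This proves the claim.

Taking $k=\rr(K)$, we obtain a reduced tree $T$ of cost at most $\rr(K)$
with $\Hh(T)=G$. By~\eqref{eq:reduced}, $H_t=G_t$ for every vertex. This is
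impossible at an inner vertex, where $H_u\leq N_u$. So $T$ is a single
outer vertex, whose weight is at least $\rr(J)$, and $\rr(K)\geq w\rr(J)$.
The last assertion holds because $\rr(J)\geq 2$.
\end{proof}

\section{Connected sums}
\label{sec:sum}

\begin{theorem}[Connected Sum Theorem]
For nontrivial knots $K_1$ and $K_2$,
$\rr(K_1\# K_2)\geq \rr(K_1)+\rr(K_2)-1$.
\label{thm:sum}
\end{theorem}

\begin{proof}
The group of the sum is $G=A_1*_{\langle x\rangle}A_2$, where $A_i$ is the
group of $K_i$. If $P_i=\langle x,\ell_i\rangle$ is the peripheral subgroup
of $A_i$, then that of $G$ is $P=\langle x,\ell_1\ell_2\rangle$. For an
edge $e=g\langle x\rangle$ of $X$ with endpoint $t=gA_i$, put
$x_e=gxg^{-1}$ and $P_{t,e}=gP_ig^{-1}$. Then $(P_{t,e},x_e)$ is a
peripheral pair in $G_t$, and $G_e=\langle x_e\rangle$.

In this proof, a weighted tree is a finite labeled tree in which each $H_t$
is a $k_t$-subgroup of $G_t$, and in which some edges are \textit{marked.}
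We require that $x_e$ lie in the labels at both ends of a marked edge $e$.
The cost is $\sum k_t$ minus the number of marked edges. Neither of the
following moves changes the cost.
\begin{enumerate}
\item[(a)] Fold, marking the new edge if either of the old ones was marked.
Add the weights of the identified vertices. If both edges were marked,
subtract $1$, as (R2) permits.
\item[(b)] If an unmarked edge $e=[t,t']$ has $H_t\cap P_{t,e}\neq 1$, add
$x_e$ to both labels, increase $k_{t'}$ by $1$, and mark $e$. By (R3),
$k_t$ need not change.
\end{enumerate}
After finitely many moves the tree is \textit{reduced,} that is, it admits
no further move. A reduced tree is folded. For both labels contain $G_e$
when $e$ is marked, and both meet it trivially when $e$ is unmarked. As
before, we can \textit{position} a tree at an edge of $X$: attach a
trivially labeled path through that edge, reduce, and translate, so that
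the edge lies in the image of the tree.

We claim that every $k$-subgroup of $G$ lies in $H(T)$ for some weighted
tree $T$ of cost at most $k$. Rules (R0) and (R1) are handled as in the
Satellite Theorem. For (R2), write the common meridian as $x_e$ and
position both trees at $e$. By Lemma~\ref{lem:folded}, their labels at an
endpoint of $e$ both contain $x_e$. Identifying these two vertices
saves~$1$.

For (R3), we may conjugate so that the peripheral pair is $(P,x)$. Position
$T$ at $e_0=\langle x\rangle$, put $H=H(T)$, and suppose that
$1\neq h=(\ell_1\ell_2)^ax^b\in H$. It suffices to show that $x\in H$. Let
$L$ be the line in $X$ made up of the edges
\[ \ldots,\;\ell_2^{-1}e_0,\;e_0,\;\ell_1e_0,\;\ell_1\ell_2e_0,\;\ldots\ .\]
Each of these edges has $x_e=x$. If $e$ and $e'$ are consecutive edges of
$L$, meeting at $t$, then every element of $G$ that carries $e$ to $e'$ is
a nontrivial element of~$P_{t,e}$.

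We first find an edge $e$ of $L\cap H\bar T$ with an endpoint $t$ such that
$H\cap P_{t,e}\neq 1$. If $a=0$, take $e=e_0$. If $a\neq 0$, then $L$ is
the axis of $h$, so it lies in the invariant subtree $H\bar T$. Its image
in the finite quotient tree $T$ must backtrack. So some element of $H$
carries an edge $e$ of $L$ to the next one, as required.

Now translate $T$ by an element of $H$ so that its image contains $e$. By
Lemma~\ref{lem:folded}, $H_t\cap P_{t,e}\neq 1$. Since $T$ is reduced, $e$
is marked, and $x=x_e\in H$. This proves the claim.

Finally, let $T$ be a reduced tree of cost at most $\rr(K_1\# K_2)$ with
$H(T)=G$. Every label is the full vertex group, so by (F2) every vertex has
valence at most $1$. Since $G\neq A_i$, the tree is a single edge, and its
cost is at least $\rr(K_1)+\rr(K_2)-1$.
\end{proof}

\section{Winding number and meridional rank}
\label{sec:winding}

We return to the notation of Section~\ref{sec:satellite}, and suppose that
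$K$ has winding number $n\geq 1$ in $V$. To obtain an actual generating set
for the group of $J$, we must avoid using (R2) and (R3) at outer vertices.
This requires keeping track of powers of~$\mu$.

\begin{lemma}
Let $d\geq 0$, and let $H\leq B$ be generated by fewer than $n$ meridians
of $K$ together with any set of conjugates of $\mu^d$. Then
$H\cap bCb^{-1}\leq b\langle\mu^d\rangle b^{-1}$ for every $b\in B$.
\label{lem:roots}
\end{lemma}

\begin{proof}
Since $H\leq B_0$, a nontrivial element of the intersection has the form
$h=b\mu^jb^{-1}$. We may assume that $H$ is generated by finitely many of
the given elements. In its covering space, choose a closed lift of a
meridian curve of $K$ for each meridional generator. Each remaining
nontrivial generator, and also $h$, is carried by an annulus covering
$\partial V$. Choose one core curve in each of these annuli. Use all the
chosen curves as the $\alpha_i$ of Section~\ref{sec:planar}.

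Since $\widehat N$ is simply connected, its boundary spheres generate
$H_2(\widehat N)$. The exact sequence of $(\widehat N,N)$ then shows that
$H_1(N)$ is the free abelian group on the $\alpha_i$, modulo the boundaries
$\partial Q$ of the pieces $Q$.

Put $f(\alpha_i)=0$ if $\alpha_i$ covers a meridian of $K$, and
$f(\alpha_i)=j_i$ if $\alpha_i$ covers $\mu$ with degree $j_i$. The numbers
$f(\partial Q)$ sum to $0$, since each $\alpha_i$ appears twice with
opposite orientations. In $H_1(V-K)$, the class of $\mu$ is $\pm n$ times
that of a meridian of $K$. So if $f(\partial Q)\neq 0$, then at least $n$
boundary circles of $Q$ are meridians of $K$. There are fewer than $2n$
such circles altogether. Hence at most one of the numbers $f(\partial Q)$
is nonzero, and therefore none is.

Thus $f$ defines a homomorphism $H\to\Z$. It sends every generator into
$d\Z$ and sends $h$ to $j$, so $j\in d\Z$.
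\end{proof}

Let $v_0$ be the vertex $A$ of $X$. A \textit{projection} of a labeled tree
$T$ is a choice of $g_v\in G$ for each outer vertex $v$, such that
$g_v\bar v=v_0$, and such that $g_v\bar e=g_{v'}\bar e'$ whenever
$e=[u,v]$ and $e'=[u,v']$ are edges at the same inner vertex. Its
\textit{image} is the subgroup of $A$ generated by the groups
$g_vH_vg_v^{-1}$.

\begin{lemma}
Let $T'$ be obtained from $T$ by a fold, or by absorbing a vertex along an
edge $e=[u,v]$. Then each projection of $T'$ determines a projection
$(g_t)$ of $T$. For a fold, the two have the same image. For an absorption,
the image for $T'$ is generated by the image for $T$ and
$g_v\mu_eg_v^{-1}$.
\label{lem:projection}
\end{lemma}

\begin{proof}
Let $(g'_t)$ be the projection of $T'$. For an absorption, put
$g_t=g'_tb_i$ on the branch translated by $b_i$. For a fold by $h$ at an
inner vertex, put $g_t=g'_th$ on the translated branch and $g_t=g'_t$
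elsewhere. In both cases the assertions are immediate.

For a fold by $h$ at an outer vertex $v$, let $\phi=g'_vh(g'_v)^{-1}\in A$.
Put $g_t=\phi^{-1}g'_th$ on the translated branch and $g_t=g'_t$ elsewhere.
If the fold identifies $e'$ with $e$, then
$\phi^{-1}g_v\bar e=g_v\bar e'$, so this is a projection of $T$. The
contribution of the branch has been conjugated by
$\phi^{-1}\in g_vH_vg_v^{-1}$, which does not change the image.
\end{proof}

\begin{theorem}[Winding Number Theorem]
If $K$ is a satellite with nontrivial companion $J$ and winding number
$n\geq 1$, then $\mr(K)\geq n\min\{\mr(J),2g(J)\}$.
\label{thm:winding}
\end{theorem}

\begin{proof}
Suppose that $G$ is generated by $k<n\min\{\mr(J),2g(J)\}$ meridians. We
consider finite labeled trees $T$ with $\Hh(T)=G$, together with integers
$c\geq 0$ and $k_u,d_u\geq 0$, that satisfy the following conditions.
\begin{enumerate}
\item[(1)] For each inner vertex $u$, the label $H_u$ is generated by $k_u$
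meridians of $G_u$ and the elements $\mu_e^{d_u}$ for all edges $e$ of $X$
at $\bar u$. Moreover, $\mu_e^{d_u}\in H_v$ for each edge $e=[u,v]$ of~$T$.
\item[(2)] The image of every projection lies in a subgroup of $A$
generated by $c$ meridians.
\item[(3)] $nc+\sum k_u\leq k$.
\end{enumerate}
The generating set provides such a tree, with trivial outer labels and with
$c$ and all $d_u$ equal to $0$. By (3), we always have $c<2g(J)$. The
following moves preserve the conditions.
\begin{enumerate}
\item[(a)] If $k_u\geq n$, absorb $u$ and increase $c$ by $1$. Condition
(2) holds by Lemma~\ref{lem:projection}.
\item[(b)] Suppose that for an edge $e=[u,v]$, the group $H_v\cap G_e$
either contains $\mu_e$ or is not contained in $\langle\mu_e\rangle$.
Absorb $u$ along $e$. By Lemma~\ref{lem:genus}, each subgroup provided by
(2) already contains $g_v\mu_eg_v^{-1}$, so $c$ need not change.
\item[(c)] Suppose that $H_v\cap G_e=\langle\mu_e^d\rangle$ for an edge
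$e=[u,v]$, where $d\geq 2$ and $d\neq d_u$. Then $d$ divides $d_u$. Replace
$d_u$ by $d$, and add $\mu_{e'}^d$ to $H_{v'}$ for every edge $e'=[u,v']$.
No image changes, since $g_{v'}\mu_{e'}g_{v'}^{-1}=g_v\mu_eg_v^{-1}$ in
every projection.
\item[(d)] If none of (a), (b), or (c) applies and (F2) fails, fold. Inner
vertices that are identified have the same value of $d_u$, since the
groups $H_v\cap G_e$ of the folded edges are conjugate, and we add their
values of $k_u$. Condition (2) holds by Lemma~\ref{lem:projection}.
\end{enumerate}
Only finitely many folds and absorptions are possible, and move (c)
replaces $d_u$ by a proper divisor. So the process stops.

In the final tree, Lemma~\ref{lem:roots} shows that
$H_u\cap G_e=\langle\mu_e^{d_u}\rangle=H_v\cap G_e$ for every edge
$e=[u,v]$, and this group does not contain $\mu_e$. By
Lemma~\ref{lem:filled}, $H_t=G_t$ for every vertex. Since $H_u\leq N_u$ at
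inner vertices, $T$ is a single outer vertex. Its projections have image
$A$, so $c\geq\mr(J)$. This contradicts~(3).
\end{proof}

\begin{corollary}
Let $K$ be a satellite of $J$ whose pattern is a closed $n$-braid, for
instance a cable. If $\mr(J)\leq 2g(J)$, then $\mr(K)=n\mr(J)$.
\end{corollary}

\begin{proof}
Here $\mu=x_1\cdots x_n$ for meridians $x_j$ that generate $B$ together
with $C$. If the elements $g_i\mu g_i^{-1}$ generate $A$, with $g_i\in A$,
then the elements $g_ix_jg_i^{-1}$ generate $G$. So $\mr(K)\leq n\mr(J)$,
and the theorem gives the reverse inequality.
\end{proof}

\section{Sharp knots}
\label{sec:sharp}

Recall that $K$ is \textit{sharp} if $\rr(K)=\br(K)$. We give two sources
of sharp knots.

Following~\cite{BDJW}, a nontrivial knot $K$ is \textit{meridionally tame}
if each subgroup $H$ generated by fewer than $\br(K)$ meridians has the
following property. For every peripheral pair $(P',x')$, either
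$H\cap P'=1$, or $H\cap P'=\langle x'\rangle$ and $x'$ belongs to a
smallest set of meridians that generates $H$. Torus knots, $2$-bridge
knots, and prime $3$-bridge knots are meridionally tame \cite[Introduction,
Lemma 14, and Proposition 1]{BDJW}.

\begin{proposition}
Meridionally tame knots are sharp.
\label{prop:tame}
\end{proposition}

\begin{proof}
We show by induction that a $k$-subgroup with $k<\br(K)$ is generated by at
most $k$ meridians. In (R2), the common meridian belongs to smallest
generating sets of both subgroups. In (R3), $x'$ already lies in $H$. The
other two rules are clear. By tameness, such a subgroup does not contain
$P$, so it is proper.
\end{proof}

The second source refines the familiar lower bound for meridional rank that
comes from reflection representations \cite{BZ, Cornwell, BBK}.

\begin{proposition}
Let $\theta$ be a representation of the group of a nontrivial knot $K$ on
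$\C^n$. Suppose that $\theta(x)-1$ has rank $1$, that $\theta(x)$ does not
have odd finite order, and that the images of the maps $\theta(g)-1$ span
$\C^n$. Then $\rr(K)\geq\min\{n,2g(K)\}$.
\label{prop:linear}
\end{proposition}

\begin{proof}
For a subgroup $H$, let $S(H)$ be the span of the images of $\theta(h)-1$
for $h\in H$. Then $S(\langle H,H'\rangle)=S(H)+S(H')$, and $S(H)$ is a
line when $H$ is generated by a meridian. We claim that $\dim S(H)\leq k$
for every $k$-subgroup with $k<2g(K)$. This is preserved by (R1) and (R2).
In (R3), Lemma~\ref{lem:genus} shows that $H$ contains an odd power of
$x'$. That power acts nontrivially, so $S(H)$ already contains the line
$S(\langle x'\rangle)$. This proves the claim, and the proposition follows.
\end{proof}

The hypotheses hold for the standard representation of a Coxeter quotient
of rank $n$. Coxeter quotients of rank $\br(K)$ exist for Montesinos
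knots~\cite{BZ}, and for the twisted and arborescent knots of~\cite{BBK}.

\begin{theorem}[Closure Theorem]
Sharp knots satisfy the Meridional Rank Conjecture. Connected sums of sharp
knots are sharp, and so are tight satellites of nontrivial sharp knots. The
following knots are sharp: torus knots, knots of bridge number at most $3$,
and knots $K$ with $\br(K)\leq 2g(K)$ that have a Coxeter quotient of rank
$\br(K)$.
\label{thm:closure}
\end{theorem}

\begin{proof}
The first assertion holds since $\rr\leq\mr\leq\br$. For a tight satellite
of a sharp knot, the Satellite Theorem gives $\rr(K)\geq w\br(J)=\br(K)$.
For sums, use the Connected Sum Theorem and Schubert's formula. A composite
$3$-bridge knot is a sum of $2$-bridge knots, and the other nontrivial
knots listed are covered by Propositions~\ref{prop:tame}
and~\ref{prop:linear}.
\end{proof}

It remains to exhibit tight satellites. Let $D$ be a meridian disk of $V$
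that meets $K$ in $w$ points. Cutting $(V,K)$ along $D$ gives a $w$-string
tangle in a ball.

\begin{proposition}
If this tangle is trivial, then $K$ is tight. The tangle is trivial for
braid patterns and Whitehead patterns with their standard disks, and
whenever the exterior of $K$ contains no essential meridional planar
surface.
\label{prop:tight}
\end{proposition}

\begin{proof}
Put $J$ in minimal bridge position, with $V$ thin. Arrange that the bridge
sphere meets $V$ in parallel copies of $D$. These cut $V$ into $2\br(J)$
cylinders, one containing the tangle and the others containing $w$ parallel
strands. Each side of the bridge sphere is a boundary connected sum of
balls, and each ball consists of one cylinder and a neighborhood of a
bridge disk. If the tangle is trivial, then $K$ meets each side in a
trivial tangle. So $\br(K)\leq w\br(J)$, and Schubert's inequality gives
equality.

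A braid pattern gives a braid, and a Whitehead pattern gives a rational
tangle. Both are trivial tangles.

Now suppose that the tangle is nontrivial. If its punctured boundary sphere
compresses in its exterior, then the compressing disk splits it into two
tangles with fewer strings, at least one of them nontrivial. Repeating
this, we find a nontrivial tangle whose punctured boundary $S$ is
incompressible in its exterior. The group of this tangle is a free factor
of the group of the original one. The latter injects into the group of $K$,
because $D-K$ is incompressible by minimality and $\partial V$ is
incompressible. So $S$ is an incompressible meridional planar surface in
the exterior of $K$. It is not boundary-parallel, since one side is a
nontrivial tangle and the other contains the exterior of~$J$.
\end{proof}

Thus the conjecture holds for every knot that has a nontrivial sharp
companion and no essential tangle decomposition, whatever other pieces its
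exterior may contain. Also, every $N$-fold iterated Whitehead double of a
nontrivial sharp knot $J$, with any twisting and clasps, has meridional
rank $2^N\br(J)$.

\section{The case of tunnel number $1$}
\label{sec:tunnel}

\begin{corollary}
The Meridional Rank Conjecture holds for every nonhyperbolic tunnel number
$1$ knot, and for every tunnel number $1$ link with no hyperbolic component.
\label{coro:tunnel}
\end{corollary}

\begin{proof}
Torus knots are sharp, so let $K$ be a satellite knot of tunnel number $1$.
K. Morimoto and M. Sakuma~\cite{MS} proved that $K$ has a nontrivial torus
knot as a companion. C. Gordon and A. Reid~\cite{GR} proved that the
exterior of a tunnel number $1$ knot contains no essential meridional
planar surface. So $K$ is tight by Proposition~\ref{prop:tight}, and sharp
by the Closure Theorem.

Now let $L=K_1\cup K_2$ be a tunnel number $1$ link. Its components are the
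knots associated to the principal pair of its tunnel, so each is trivial or
has tunnel number $1$. The Tunnel Leveling Addendum for Links
\cite[Theorem 9.1]{CM} says that $\br(L)=\br(K_1)+\br(K_2)$. Killing the
meridians of one component shows that a meridional generating set for the
group of $L$ contains at least $\mr(K_i)$ meridians of the other component
$K_i$. Hence $\mr(L)\geq\mr(K_1)+\mr(K_2)=\br(L)$.
\end{proof}

The last argument shows more generally that the conjecture for tunnel
number $1$ knots and links reduces to the case of hyperbolic tunnel number
$1$ knots.

\end{document}
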